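\documentclass[11pt]{article}

\usepackage{amsmath}
\usepackage{amssymb}

\def\M{{\cal M}}
\def\B{{\cal B}}
\def\TT{{\cal T}}
\def\D{{\cal D}}
\def\E{{\cal E}}
\def\R{{\cal R}}
\def\F{\mathbb{F}}
\def\Z{\mathbb{Z}}
\def\one{{\bf 1}}
\def\inv{^{-1}}
\def\wt{\widetilde}
\def\wh{\widehat}
\def\p{\varphi}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Problem}[Theorem]{Problem}

\newcommand{\proof}{\par\medbreak\noindent{\bf Proof}.\enspace}
\newcommand{\qed}{ $\square$\par\bigbreak}

\title{The freeness problem for automaton groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Inverse transducers are used to prove that no algorithm decides whether the group generated by a finite invertible Mealy automaton is free. This answers a question of Grigorchuk, Nekrashevych and Sushchansky. The result holds for bireversible automata over a fixed alphabet, even when the group is known either to be freely generated by the states, or to contain $F_2 \times F_2$ and admit no finite presentation. It follows that it is undecidable whether a cocompact lattice in a product of two trees acts faithfully on a given factor.
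\end{abstract}

\section{Introduction}

All alphabets and automata in this paper are finite, and an automaton group is always the group generated by {\em all} the states of an invertible Mealy automaton.

Free groups were slow to appear among automaton groups. Aleshin proposed an example in 1983 \cite{Ale}, and Brunner and Sidki obtained free groups of finite-state transformations from an action of $GL_n(\Z)$ \cite{BS}. The first automata whose states were proved to generate a nonabelian free group are due to Glasner and Mozes \cite{GM}. Vorobets and Vorobets then showed that Aleshin's automaton is another one \cite{VV}, and further series followed (see \cite{SVV}). All these automata are bireversible, in the sense of Macedo\'nska, Nekrashevych and Sushchansky \cite{MNS}.

In 2000, Grigorchuk, Nekrashevych and Sushchansky asked for algorithms recognizing several properties of the group or semigroup generated by a given automaton, freeness among them \cite[Section 7.2]{GNS}. Several problems of this kind have since been proved undecidable: the conjugacy problem by \v{S}uni\'c and Ventura \cite{SV}, the finiteness problem for semigroups by Gillibert \cite{Gil1}, and the order problem by Gillibert \cite{Gil2} and by Bartholdi and Mitrofanov \cite{BM}.

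The closest earlier result is that of D'Angeli, Rodaro and W\"achter, who proved in 2024 that freeness is undecidable for automaton semigroups and monoids \cite{DRW}. Their automata are not invertible, and to our knowledge the case of groups has remained open. Recently, Yang and Zhang showed that it is undecidable whether two integral matrices generate a free group \cite{YZ}. Through \cite{BS}, this settles the question for two chosen states of an automaton. It does not settle it for the automaton group, since the other states bring in a normal abelian subgroup of translations.

We prove that the freeness problem for automaton groups is undecidable, already for bireversible automata over a fixed alphabet (Theorem \ref{main}). It does not matter whether one asks for the states to form a basis or only for the group to be free. The same construction shows that finite presentability and hyperbolicity are undecidable.

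We use inverse transducers as defined in Silva's work on fixed points in virtually free groups \cite{Sil}, which extends an argument of Goldstein and Turner \cite{GT}. There, an endomorphism is replaced by a finite inverse transducer acting on a free group, and a word is analysed by attaching a group element to each of its prefixes. Here we design the transducers in order to produce a group. We too attach elements to prefixes, and these, which we call addresses, determine which conjugates of the generators commute. The fixed point theorem of \cite{Sil} is not itself needed. Inverse transducers are also the tool in Carvalho's proof that the Post correspondence problem for free groups is undecidable \cite{Car}.

Some other ideas are borrowed. The description of relations by an inverse transducer is due to D'Angeli and Rodaro \cite{DR}, and proving freeness through the orbits of the dual automaton is the strategy of \cite{VV}. Our way of controlling these orbits imitates the Magnus expansion, using reversible register operations in the spirit of Ben-Or and Cleve \cite{BC}. Combining affine automata with Mihailova's subgroup is an idea of \cite{SV}, and bireversible automata acting on power series appear in \cite{SS}.

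Section 2 collects the definitions. In Section 3 we translate the problem into inverse transducers and show that it depends only on the bireversible part of an automaton. Section 4 contains the combinatorial lemma used to exclude relations.

In Section 5 we build an automaton with prescribed commutation relations, and in Section 6 we prove that it has no others. The undecidability results are derived in Section 7. Section 8 contains examples and some questions.

\section{Preliminaries}

Mappings act on the right. For an alphabet $Q$, we write $\wt{Q} = Q \cup Q\inv$ and denote by $F_Q$ the free group on $Q$. A word of $\wt{Q}^*$ is {\em reduced} if no two adjacent letters are mutually inverse. We write $[g,h] = ghg\inv h\inv$, and $\F_p$ is the field with $p$ elements.

The {\em graph group} of a (possibly infinite) simple graph is generated by the vertices, subject to the commutation of adjacent vertices. Each set of vertices generates a retract, which is the graph group of the induced subgraph.

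We shall use the following theorem of Mihailova:

\begin{Proposition}
\label{miha}
{\rm \cite{Mih}, \cite[Section IV.4]{LS}}
There is a finitely generated subgroup $K$ of $F_2 \times F_2$ for which no algorithm decides whether a given element of $F_2 \times F_2$ lies in $K$.
\end{Proposition}

A (Mealy) {\em automaton} $\M = (Q,X)$ consists of a set $Q$ of states, an alphabet $X$ and two mappings
$$X \times Q \to X: (x,q) \mapsto x^q, \qquad X \times Q \to Q: (x,q) \mapsto q|_x.$$
Each state defines a transformation of $X^*$, which fixes the empty word and satisfies
$$(xv)^q = x^q\, v^{q|_x} \qquad (x \in X,\; v \in X^*).$$
The same formula defines the {\em section} $g|_x$ of any transformation $g$ of $X^*$ preserving lengths and prefixes, and $(gh)|_x = (g|_x)(h|_{x^g})$. Iterating, we get sections $g|_v$ for $v \in X^*$. The automaton is:
\begin{itemize}
\item {\em invertible} if $x \mapsto x^q$ is a permutation of $X$ for every $q$;
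\item {\em reversible} if $q \mapsto q|_x$ is a permutation of $Q$ for every $x$;
\item {\em bireversible} if it is invertible and reversible, and $(x,q) \mapsto (x^q,q|_x)$ is a permutation of $X \times Q$.
\end{itemize}
If $\M$ is invertible, its states define permutations of $X^*$, and these generate the {\em automaton group} $G(\M)$. We say that $Q$ is a {\em basis} of $G(\M)$ if the natural epimorphism $F_Q \to G(\M)$ is injective.

Let $(Q,X)$ and $(Q',X)$ be automata over the same alphabet. Their {\em union} has the disjoint union of $Q$ and $Q'$ as set of states. Their {\em product} has states $(q,q') \in Q \times Q'$, with
$$x^{(q,q')} = (x^q)^{q'}, \qquad (q,q')|_x = (q|_x,\, q'|_{x^q}),$$
so that $(q,q')$ defines the transformation $qq'$. An automaton is {\em minimal} if distinct states define distinct transformations. The usual minimization algorithm identifies the states which define the same transformation.

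\begin{Lemma}
\label{closure}
\begin{itemize}
\item[(i)] Unions and products of bireversible automata are bireversible.
\item[(ii)] Minimization preserves invertibility and reversibility.
\end{itemize}
\end{Lemma}

\proof
(i) The case of unions is clear, and so is the invertibility of a product. From $x$ and $(q|_x,q'|_{x^q})$ we recover $q$, then $x^q$, then $q'$. From $((x^q)^{q'}, q|_x, q'|_{x^q})$ we recover $(x^q,q')$ and then $(x,q)$.

(ii) Invertibility is clear. After minimization, $q \mapsto q|_x$ is still a surjection of a finite set onto itself.
\qed

\section{Inverse transducers}

A {\em transducer} over $\wt{Q}$ has a finite set of states $X$ and, for all $x \in X$ and $e \in \wt{Q}$, exactly one edge $x \xrightarrow{e|v} y$ leaving $x$ with input $e$. The word $v \in \wt{Q}^*$ is the output of the edge. As in \cite[Section 3]{Sil}, the transducer is {\em inverse} if each such edge comes with the edge $y \xrightarrow{e\inv|v\inv} x$.

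We do not fix an initial state. For $w \in \wt{Q}^*$, the path leaving $x$ with input $w$ ends at a state $x^w$ and has an output $w\wh{x}$. If $x^w = x$, we say that $w$ is a {\em loop} at $x$. In an inverse transducer, $x^w$ depends only on the image of $w$ in $F_Q$, and $\wh{x}$ induces a mapping $\wt{x}: F_Q \to F_Q$ \cite[Proposition 3.1]{Sil}. The loops at $x$ form a subgroup of finite index of $F_Q$, on which $\wt{x}$ is a homomorphism.

We call an inverse transducer {\em literal} if every input in $Q$ has an output in $Q$. Such a transducer is determined by its edges with input in $Q$, and these are subject only to the condition that each letter permutes the states. Hence literal inverse transducers correspond to invertible automata: the {\em dual} of $\M = (Q,X)$ has state set $X$ and edges
$$x \xrightarrow{q \,|\, (q|_x)} x^q \qquad (x \in X,\; q \in Q),$$
together with their inverses. Thus $X$ is the alphabet of $\M$ and the state set of its dual. By induction on $|w|$, the element of $G(\M)$ represented by $w \in \wt{Q}^*$ satisfies
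\begin{equation}
\label{rec}
(xv)^w = x^w\, v^{w\wh{x}} \qquad (x \in X,\; v \in X^*).
\end{equation}
A literal inverse transducer is {\em bijective} if, at each state, distinct inputs have distinct outputs.

\begin{Proposition}
\label{dual}
Let $\M = (Q,X)$ be an invertible automaton.
\begin{itemize}
\item[(i)] The words representing $1$ in $G(\M)$ form the largest subset of $\wt{Q}^*$ which consists of loops at every $x \in X$ and is closed under every $\wh{x}$.
\item[(ii)] $\M$ is bireversible if and only if its dual is bijective.
\item[(iii)] In that case, the mappings $\wh{x}$ generate a group $\Phi_m$ of permutations of $\wt{Q}^m$ for each $m$. This group preserves the set of reduced words and the set of words representing $1$.
\end{itemize}
\end{Proposition}

\proof
(i) By (\ref{rec}), the words representing $1$ have both properties. If a set has both properties, (\ref{rec}) and induction on $|v|$ show that its words fix every $v \in X^*$.

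(ii) The inputs in $Q$ have distinct outputs at every state if and only if $\M$ is reversible. The inputs in $Q\inv$ have distinct outputs at every state if and only if $(x^q,q|_x)$ determines $q$, and hence $x$.

(iii) The input of a path can be recovered letter by letter from its initial state and its output, so $\wh{x}$ permutes $\wt{Q}^m$. After an edge with label $e|e'$, the only input with output $(e')\inv$ is $e\inv$. Hence reduced words go to reduced words. Finally, $\Phi_m$ is finite, so its elements are products of mappings $\wh{x}$, and (i) applies.
\qed

The next lemma allows us to act in a prescribed way on a factor of a word.

\begin{Lemma}
\label{rebase}
Let $s \in \wt{Q}^*$ and let $x_1,\ldots,x_m$ be states of an inverse transducer. There are states $y_1,\ldots,y_m$, with $y_i$ in the connected component of $x_i$, such that
$$(sw)\wh{y}_1\cdots\wh{y}_m = (s\wh{y}_1\cdots\wh{y}_m)(w\wh{x}_1\cdots\wh{x}_m)$$
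for every $w \in \wt{Q}^*$.
\end{Lemma}

\proof
Every word permutes the states of each component. So we may choose $y_1,y_2,\ldots$ in turn, in such a way that the input $s\wh{y}_1\cdots\wh{y}_{i-1}$ leads from $y_i$ to $x_i$.
\qed

We finish the section with a result which is not needed later, but explains why only bijective transducers will be used. Let $X_b \subseteq X$ consist of the states of the bijective connected components of the dual of $\M$. Restricting the alphabet to $X_b$ gives a bireversible automaton $\M_b$, whose group is trivial if $X_b = \emptyset$.

\begin{Theorem}
\label{part}
Let $\M = (Q,X)$ be an invertible automaton with $|Q| \geq 2$. Then $Q$ is a basis of $G(\M)$ if and only if it is a basis of $G(\M_b)$.
\end{Theorem}

\proof
Let $N \leq N_b$ be the kernels of $F_Q \to G(\M)$ and $F_Q \to G(\M_b)$. Assuming $N_b \neq 1$, we must show that $N \neq 1$. Recall that finitely many nontrivial normal subgroups of a nonabelian free group have nontrivial intersection.

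Let $x \notin X_b$ lie in a component with $m$ states. The group of loops at $x$ has rank $m(|Q|-1)+1$. Its image under $\wt{x}$ is read on the same graph labelled by the outputs, and this graph is not folded in the sense of \cite{Sta}. Folding it leaves $m' \leq m$ vertices, at most $m'|Q|$ edges with label in $Q$, and fewer than $m|Q|$ such edges. So the image has smaller rank, and $\wt{x}$ is not injective on the loops at $x$.

Let $U$ be the finite index subgroup of all elements of $F_Q$ which are loops at every state. It follows that
$$U_0 = \{ g \in U \mid g\wt{x} = 1 \mbox{ for every } x \notin X_b \}$$
is nontrivial. It is normal in $F_Q$, since the transducer is inverse. Choose $g_0 \neq 1$ in $U_0 \cap N_b$.

The mappings $\wt{x}$ with $x \in X_b$ generate a group $\Psi$ of length-preserving permutations of $F_Q$, which restrict to automorphisms of $N_b$. The orbit $g_0\Psi$ is finite and $N_b$ is a nonabelian free group. Hence some $g \neq 1$ lies in the normal closure in $N_b$ of each element of $g_0\Psi$. For $\psi \in \Psi$, the element $g$ lies in the normal closure of $g_0\psi\inv$, so $g\psi$ lies in that of $g_0$, which is contained in $U_0$. Thus $g\Psi \cup \{1\}$ consists of loops at every state and is closed under every $\wt{x}$. By Proposition \ref{dual}(i), $g \in N$.
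\qed

\section{Changing a single label}

Fix $n \geq 1$ and let $V$ be the algebra of all functions $\{1,\ldots,n\} \to \F_2$, with identity $\one$. We say that $f \in V$ {\em starts at} $p$ if $f(p) = 1$ and $f(q) = 0$ for all $q < p$. Fix also $\nu \in V$. In the applications, $\nu(p) = 1$ means that the $p$-th letter under consideration has exponent $-1$.

For $S \subseteq \{1,\ldots,n\}$, we define a linear mapping $J_S: V \to V$ by
$$(fJ_S)(p) = \left\{
\begin{array}{ll}
\displaystyle \nu(p)f(p) + \sum_{q \in S,\; q < p} f(q) & \mbox{ if } p \in S,\\
0 & \mbox{ otherwise.}
\end{array}
\right.$$

A {\em labelling} is a triple $u = (u_1,u_2,u_3) \in V^3$. It assigns a {\em label} $u(p) \in \F_2^3$ to each position $p$. From now on, $(j,k,l)$ denotes an arrangement of $1,2,3$. If $D \in V$ is an expression in $u_k$ and $u_l$, we write $\langle j,D \rangle$ for the involution of $V^3$ which adds $D$ to $u_j$.

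Let $H$ be a group of permutations of $V^3$ such that
\begin{equation}
\label{basic}
\langle j,\one \rangle,\; \langle j,u_k \rangle,\; \langle j,u_ku_l \rangle \in H \quad \mbox{for every arrangement } (j,k,l).
\end{equation}
With respect to $H$, we say that:
\begin{itemize}
\item $m \in V$ is a {\em mask} if $\langle j,mu_k \rangle \in H$ for all $j \neq k$;
\item two positions are {\em separated} if some mask takes different values on them;
\item two positions are {\em linked} if both lie in a set $S$ such that $\langle j,u_kJ_S \rangle \in H$ for all $j \neq k$.
\end{itemize}

\begin{Lemma}
\label{key}
Let $O$ be an orbit of $H$. Assume that each position $p$ satisfies one of the following conditions:
\begin{itemize}
\item[(A)] $p$ is separated from every $q < p$;
\item[(B)] some $p' < p$ is linked with $p$, every $q$ with $p' < q < p$ is separated from both $p'$ and $p$, and
$$p',p \mbox{ are separated,} \quad \mbox{or } \nu(p') = \nu(p), \quad \mbox{or } u(p') \neq u(p) \mbox{ for every } u \in O.$$
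\end{itemize}
Then $O$ contains two labellings which differ exactly in the entry $u_1(n)$.
\end{Lemma}

\proof
Fix a choice of $p'$ for each $p$ not satisfying (A). We say that $p$ is {\em $l$-good} for a labelling $u$ if it satisfies (A), or $p'$ and $p$ are separated, or $\nu(p') = \nu(p)$, or $u_l(p') \neq u_l(p)$. By hypothesis, if $u \in O$, then each position is $l$-good for at least one $l$.

\medskip

\noindent
\underline{Claim}: if $u \in O$, the positions $1,\ldots,p$ are $l$-good for $u$ and $j \neq l$, then we can add to $u_j$ some $f \in V$ starting at $p$ without leaving $O$.

\medskip

Identify with $V^2$ the set of labellings whose $l$-th component is $u_l$. Its stabilizer in $H$ acts on $V^2$. Let $W$ consist of all $f \in V$ such that the translations by $(f,0)$ and by $(0,f)$ are both induced by this stabilizer. Then $W$ is a subspace containing $\one$.

Suppose that $L: V \to V$ is linear and that both mappings
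$$(f_1,f_2) \mapsto (f_1 + f_2L,\, f_2), \qquad (f_1,f_2) \mapsto (f_1,\, f_2 + f_1L)$$
are induced. Conjugating the translations by $(0,f)$ and $(f,0)$ by these mappings, we get the translations by $(fL,f)$ and $(f,fL)$. Hence $WL \subseteq W$. Thus $W$ is closed under $J_S$, for every $S$ as in the definition of linked positions. It is also closed under multiplication by $m$ and by $\one + m$, whenever $m$ is a mask or $m = u_l$. Consequently:
\begin{itemize}
\item[$(*)$] if $q$ and $q'$ are separated, or $u_l(q) \neq u_l(q')$, then we can multiply the elements of $W$ by a function with value $1$ at $q$ and $0$ at $q'$ without leaving $W$.
\end{itemize}

We show by induction on $p$ that $W$ contains a function starting at $p$. If $p$ satisfies (A), we apply $(*)$ repeatedly to $\one$. Otherwise, take $f \in W$ starting at $p'$. By $(*)$, we may assume that $f(q) = 0$ for $p' < q < p$. Since $p$ is $l$-good, we may also assume that $f(p) = 0$ if $\nu(p') \neq \nu(p)$. Let $S$ be a set linking $p'$ and $p$, and put
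$$g = fJ_S + \nu(p')f \in W.$$
Then $g(q) = 0$ for $q \leq p'$, and
$$g(p) = 1 + (\nu(p) + \nu(p'))f(p) = 1.$$
By $(*)$, we can remove the values of $g$ strictly between $p'$ and $p$ while keeping $g(p)$. The result starts at $p$, and the Claim is proved.

Next we show by induction on $p$ that, for some $u \in O$, the positions $1,\ldots,p$ are $l$-good for all three values of $l$. Assume that this holds up to $p-1$, and choose $l$ such that $p$ is $l$-good. If $p$ is not $j$-good, then $u_j(p') = u_j(p)$. By the Claim we can change $u_j(p)$, without changing the other two components of $u$ or any label before $p$. Then $p$ becomes $j$-good, and the earlier positions are not affected. If necessary, we repeat this for the third component.

Finally, we apply the Claim with $p = n$, $l = 2$ and $j = 1$. The only function starting at $n$ is the characteristic function of $\{n\}$.
\qed

\section{An automaton with prescribed commutations}
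\label{constr}

In this section and the next, we fix two automata over the same alphabet $C$:
\begin{itemize}
\item a bireversible automaton $\B = (A,C)$;
\item a minimal, invertible and reversible automaton $\TT = (T,C)$, with $T \cap A = \emptyset$.
\end{itemize}
Let $\iota$ be a new symbol which acts as the identity on $C^*$, with $\iota|_c = \iota$ for all $c \in C$. We put
$$Q = (A \cup T \cup \{\iota\}) \times \F_2^3.$$
The two components of an element of $Q$ are its {\em type} and its {\em label} $u = (u_1,u_2,u_3)$. The elements of $P = A \times \F_2^3$ are {\em path letters}, and the others are {\em tokens}. A token is {\em white} if its type is $\iota$, and {\em black} if its type lies in $T$. The same terms apply to the inverse letters.

Let $\pi: \wt{Q}^* \to G(\B)$ be the homomorphism which erases the tokens and sends $(a,u)^{\pm 1}$ to $a^{\pm 1}$ for $a \in A$. If a token of type $\tau$ occurs in a word immediately after the prefix $s$, the {\em address} of this occurrence is the permutation $(s\pi)\tau$ of $C^*$. Our aim is to make a white token and a black token commute exactly when they have the same address.

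For $Y \subseteq C$, $c \in C$ and $\tau \in T \cup \{\iota\}$, we define
$$\chi_Y(c,\tau) = \left\{
\begin{array}{ll}
1 & \mbox{ if } \tau = \iota \mbox{ and } c \in Y,\\
1 & \mbox{ if } \tau \in T \mbox{ and } c^{\tau} \notin Y,\\
0 & \mbox{ otherwise.}
\end{array}
\right.$$

We now define some literal inverse transducers over $\wt{Q}$ by their edges with input in $Q$. The first one, $\D_0$, has state set $C$ and edges
$$c \xrightarrow{(a,u) \,|\, (a|_c,u)} c^a \quad (a \in A), \qquad c \xrightarrow{(\tau,u) \,|\, (\tau|_c,u)} c \quad (\tau \in T \cup \{\iota\}).$$
The others come in six families. They keep the type of the input letter and add an {\em increment} to the coordinate $u_j$ of its label. In the table below, $\sigma \in \F_2$, $c \in C$ and $\chi = \chi_Y(c,\tau)$. The symbol $\bullet$ denotes the state of a transducer with a single state.
$$\begin{array}{c|c|cc|cc}
 & & \multicolumn{2}{c|}{\mbox{path letter } (a,u)} & \multicolumn{2}{c}{\mbox{token } (\tau,u)}\\
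\mbox{family} & \mbox{state} & \mbox{new state} & \mbox{increment} & \mbox{new state} & \mbox{increment}\\ \hline
{\rm I} & \bullet & \bullet & \delta & \bullet & 0\\
{\rm II} & \sigma & \sigma + u_k & \sigma & \sigma & 0\\
{\rm III} & \bullet & \bullet & 0 & \bullet & \delta\\
{\rm IV} & \sigma & \sigma + u_1 & 0 & \sigma & \sigma u_k\\
{\rm V} & c & c^a & 0 & c & \chi u_k\\
{\rm VI} & (c,\sigma) & (c^a,\sigma) & 0 & (c,\sigma + \chi u_k) & \chi\sigma
\end{array}$$
In families I and III, $\delta$ is one of $1$, $u_k$, $u_ku_l$. In family I we also allow, for each $b \in A$, the increment which equals $u_k$ if $a = b$ and $0$ otherwise. Each family has one transducer for every choice of the arrangement $(j,k,l)$ and, where they occur, of $\delta$ and of $Y \subseteq C$.

In all these transducers, every letter permutes the states. Hence their disjoint union is the dual of an invertible automaton
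$$\M = \M(\B,\TT) = (Q,X).$$
This automaton is computable from $\B$ and $\TT$, and its alphabet $X$ does not depend on $\TT$.

\begin{Lemma}
\label{birev}
$\M$ is bireversible.
\end{Lemma}

\proof
The transducer $\D_0$ is bijective on path letters because $\B$ is bireversible. It is bijective on tokens because $\TT$ is reversible and tokens are loops.

Consider a row of the table, and one of the two kinds of letters. Either the increment is $0$, or neither the increment nor the new state depends on $u_j$. So, at a given state, the mapping from inputs in $Q$ to outputs has square equal to the identity. Moreover, the input and the output of an edge, when both are used as inputs, lead to the same state. Therefore the output and the end of an edge determine its beginning, and then its input. The lemma follows from Proposition \ref{dual}(ii).
\qed

\begin{Lemma}
\label{address}
Let $c$ be a state of $\D_0$. If a token has address $\alpha$ in $r \in \wt{Q}^*$, then the corresponding token of $r\wh{c}$ has the same colour and label, and has address $\alpha|_c$.
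\end{Lemma}

\proof
Write $\alpha = (s\pi)\tau$. On path letters, $\D_0$ acts as the dual of $\B$. Hence $s$ leads from $c$ to $d = c^{s\pi}$, and $(s\wh{c})\pi = (s\pi)|_c$. The new address is $((s\pi)|_c)(\tau|_d) = \alpha|_c$.
\qed

Let $\R$ be the set of all words
\begin{equation}
\label{relator}
[\xi, w\eta w\inv] = \xi\, w\eta w\inv\, \xi\inv\, w\eta\inv w\inv,
\end{equation}
where $\xi \in Q$ is a white token, $\eta \in Q$ is a black token of some type $\tau$, and $w \in \wt{P}^*$ satisfies $(w\pi)\tau = 1$.

\begin{Proposition}
\label{holds}
Every word of $\R$ represents $1$ in $G(\M)$.
\end{Proposition}

\proof
By Proposition \ref{dual}(i), it suffices to show that (\ref{relator}) is a loop at every state, with output in $\R$.

In $\D_0$ and in families I--V, tokens are loops at all states. Since the transducers are inverse, (\ref{relator}) is then a loop with output $[\xi', w'\eta'(w')\inv]$, where $\xi'$, $w'$ and $\eta'$ are the outputs of the first occurrences of $\xi$, $w$ and $\eta$. In families I--V the types do not change, so the output lies in $\R$. For $\D_0$ we use Lemma \ref{address} and $1|_c = 1$.

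Consider now a state $(c,\sigma)$ in family VI, and put $d = c^{w\pi}$. Then $d^{\tau} = c$, so exactly one of $\chi_Y(c,\iota)$ and $\chi_Y(d,\tau)$ is zero. Path letters are copied and do not change $\sigma$.

If $\chi_Y(d,\tau) = 0$, the words $w\eta^{\pm 1}w\inv$ are loops at both $(c,0)$ and $(c,1)$, and are copied. Hence $\xi\inv$ retraces the edge of $\xi$, and (\ref{relator}) is a loop with output $[\xi', w\eta w\inv]$. If $\chi_Y(c,\iota) = 0$, the letters $\xi^{\pm 1}$ are loops at both $(c,0)$ and $(c,1)$, and are copied. Hence $w\eta\inv w\inv$ retraces the path of $w\eta w\inv$, and (\ref{relator}) is a loop with output $[\xi, w\eta' w\inv]$. In both cases only a label can change, so the output lies in $\R$.
\qed

\section{The presentation}

We keep the notation of Section \ref{constr}. To show that a word does not represent $1$, we look for a word in its orbit which is not a loop at some state. We start with words containing no tokens.

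\begin{Lemma}
\label{path}
Let $w \in \wt{P}^*$ be nonempty and reduced. There is a product $\p$ of mappings $\wh{x}$, with each $x$ in family I or II, such that the first coordinates of the labels of $w\p$ have sum $1$. In particular, $w$ does not represent $1$ in $G(\M)$.
\end{Lemma}

\proof
Let $n = |w|$ and let $\nu$ record the letters of $w$ with exponent $-1$. Identify $V^3$ with the set of words obtained from $w$ by changing labels. The states in families I and II generate a group $H$ of permutations of this set.

Family I gives (\ref{basic}), and shows that positions of different types are separated. In family II, a letter with label $u$ read at the state $\sigma$ leads to $\sigma + u_k$. It receives the increment $\sigma$ if its exponent is $1$, and the increment $\sigma + u_k$ if its exponent is $-1$. So the state $0$ acts as $\langle j, u_kJ_S \rangle$ with $S = \{1,\ldots,n\}$, and any two positions are linked.

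By Proposition \ref{dual}(iii), the orbit of $w$ consists of reduced words. Hence adjacent letters with the same type and opposite exponents have different labels throughout the orbit. Thus position $1$ satisfies (A), and each $p > 1$ satisfies (B) with $p' = p-1$. One of the two words given by Lemma \ref{key} has the required sum. Since $H$ is finite, this word has the form $w\p$.

The word $w\p$ is not a loop in family II with $k = 1$. So it does not represent $1$, and neither does $w$.
\qed

Now let $r$ be a reduced word containing $n \geq 1$ tokens. We number the tokens from $1$ to $n$, and let $\nu$ record those with exponent $-1$. Let $\Omega(r)$ be the set of words obtained from $r$ by changing the labels of the tokens. We identify it with $V^3$. Let $H(r)$ be the group of permutations of $V^3$ induced by the setwise stabilizer of $\Omega(r)$ in $\Phi_{|r|}$.

\begin{Lemma}
\label{tokens}
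The group $H(r)$ satisfies (\ref{basic}), and with respect to it:
\begin{itemize}
\item[(i)] tokens with different colours or different addresses are separated;
\item[(ii)] tokens with the same colour or different addresses are linked;
\item[(iii)] the tokens $p-1$ and $p$ are separated if they are not adjacent in $r$.
\end{itemize}
\end{Lemma}

\proof
The states in families III--VI change only the labels of tokens, so they stabilize $\Omega(r)$. Family III gives (\ref{basic}).

Let $\alpha_p$ be the address of the token $p$. For $c \in C$ and $Y \subseteq C$, put
$$S(c,Y) = \{ p \mid p \mbox{ is white and } c^{\alpha_p} \in Y \} \cup \{ p \mid p \mbox{ is black and } c^{\alpha_p} \notin Y \}.$$
When $r$ is read from $c$ in family V, or from $(c,0)$ in family VI, these are the tokens at which $\chi = 1$. So family V shows that the characteristic function of $S(c,Y)$ is a mask. In family VI, the state $(c,0)$ acts as $\langle j,u_kJ_{S(c,Y)} \rangle$, by the same computation as in the proof of Lemma \ref{path}. Hence any two elements of $S(c,Y)$ are linked. Taking $Y = C$ and $Y = \emptyset$, we see that tokens of different colours are separated and tokens of the same colour are linked.

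For the remaining cases we conjugate. Let $\psi$ be a product of mappings $\wh{x}$, with each $x$ in $\D_0$ or in family I or II. Then $\psi$ preserves the labels of the tokens, and its effect on the types and on the path letters does not depend on these labels. So $\psi$ maps $\Omega(r)$ onto $\Omega(r\psi)$, as the identity of $V^3$. It also preserves colours and exponents. Therefore
\begin{equation}
\label{conj}
H(r) = H(r\psi).
\end{equation}

Suppose that $\alpha_p \neq \alpha_q$, and let $c_1 \cdots c_mc$ be a shortest word of $C^*$ on which these permutations differ. Then their sections at $c_1 \cdots c_m$ differ on the letter $c$. Take $\psi = \wh{c}_1 \cdots \wh{c}_m$ in $\D_0$. By Lemma \ref{address} and (\ref{conj}), we may replace $r$ by $r\psi$ and assume that $c^{\alpha_p} \neq c^{\alpha_q}$. If the colours differ, we choose the notation so that $p$ is white. Let $Y = \{ c^{\alpha_p} \}$. If the colours agree, $S(c,Y)$ contains exactly one of $p$ and $q$. If they differ, it contains both. This completes the proof of (i) and (ii).

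For (iii), let $w \in \wt{P}^*$ be the nonempty reduced factor of $r$ between the two tokens. By Lemmas \ref{path} and \ref{rebase}, and by (\ref{conj}), we may assume that the first coordinates of the labels of $w$ have sum $1$. The state $0$ in family IV shows that we obtain a mask by assigning to each token the sum of the first coordinates of the labels of all preceding path letters. This mask separates $p-1$ from $p$.
\qed

We can now determine the group of $\M$.

\begin{Theorem}
\label{pres}
$G(\M)$ has the presentation $\langle Q \mid \R \rangle$.
\end{Theorem}

\proof
By Proposition \ref{holds}, it suffices to show that a nontrivial element $g$ of $\langle Q \mid \R \rangle$ has nontrivial image in $G(\M)$. An {\em inversion} in a word is a pair formed by a black token and a later white token. Among the words representing $g$, we choose $r$ with the fewest tokens, then with the fewest inversions, then of least length. Then $r$ is nonempty and reduced. By Lemma \ref{path}, we may assume that it contains $n \geq 1$ tokens.

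Suppose that $r$ has a factor $\eta^{\varepsilon}w\xi^{\varepsilon'}$, where $\varepsilon,\varepsilon' = \pm 1$, $w \in \wt{P}^*$, the token $\eta$ is black of type $\tau$, the token $\xi$ is white, and the two addresses are equal. Then $w\pi = \tau$, and so $[\xi, w\inv\eta w] \in \R$. Replacing this factor by $w\xi^{\varepsilon'}w\inv\eta^{\varepsilon}w$ gives a word for $g$ with the same number of tokens and fewer inversions, a contradiction.

Divide the sequence of tokens of $r$ into {\em blocks}, the maximal runs of consecutive tokens with the same address. We have just shown that the white tokens of each block precede its black tokens. We now check the hypothesis of Lemma \ref{key} for the orbit of $r$ under $H(r)$. Position $1$ satisfies (A), so let $p > 1$.

\medskip

\noindent
\underline{Case I}: the tokens $p-1$ and $p$ have the same colour or different addresses.

\medskip

They are linked by Lemma \ref{tokens}(ii), and we take $p' = p-1$. Suppose that they are not separated. By Lemma \ref{tokens}(i) and (iii), they are adjacent in $r$ and have the same colour and address. Since $\TT$ is minimal, they have the same type. All words in the orbit are reduced, so either $\nu(p-1) = \nu(p)$ or the two labels differ throughout the orbit. Thus (B) holds.

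\medskip

\noindent
\underline{Case II}: the tokens $p-1$ and $p$ have different colours and the same address.

\medskip

Then $p$ is black and all earlier tokens of its block are white. These tokens are separated from $p$ by Lemma \ref{tokens}(i). If the block is the first one, (A) holds. Otherwise, let $p'$ be the last token of the preceding block. Its address differs from that of $p'+1,\ldots,p$. So $p'$ is separated from all these tokens and is linked with $p$, and (B) holds.

\medskip

By Lemma \ref{key}, the orbit contains two words $r'$ and $r''$ which differ exactly in the first coordinate of the label of the last token. Take a transducer in family VI with $k = 1$, and with $Y = C$ if this token is white and $Y = \emptyset$ if it is black. Then $\chi = 1$ at the last token, so $r'$ and $r''$ lead from any given state to different states. They cannot both be loops. By Proposition \ref{dual}(i) and (iii), $r$ does not represent $1$ in $G(\M)$.
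\qed

\begin{Corollary}
\label{dich}
\begin{itemize}
\item[(i)] If no state of $\TT$ defines an element of $G(\B)$, then $Q$ is a basis of $G(\M)$.
\item[(ii)] Otherwise, $G(\M)$ contains $F_2 \times F_2$ and is not finitely presented.
\end{itemize}
\end{Corollary}

\proof
(i) In this case $\R = \emptyset$.

(ii) The group $F_Q$ is the semidirect product by $F_P$ of the free group with basis $\{ vev\inv \mid v \in F_P,\; e \in Q \setminus P \}$. Hence, for every $\R' \subseteq \R$, the group $\langle Q \mid \R' \rangle$ is the semidirect product by $F_P$ of a graph group. The vertices of the graph are the pairs $(v,e)$. Its edges join $(v,\xi)$ to $(vw,\eta)$, for every $v \in F_P$ and every word (\ref{relator}) in $\R'$.

Choose $\tau \in T$ and $w \in \wt{P}^*$ with $(w\pi)\tau = 1$. Take distinct white tokens $\xi_1,\xi_2 \in Q$ and distinct black tokens $\eta_1,\eta_2 \in Q$ of type $\tau$. For $\R' = \R$, the vertices $(1,\xi_1)$, $(w,\eta_1)$, $(1,\xi_2)$, $(w,\eta_2)$ induce a cycle of length $4$. Therefore they generate $F_2 \times F_2$.

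Distinct path letters can have the same type, so the kernel of $F_P \to G(\B)$ is nontrivial, hence infinite. Thus infinitely many elements $w \in F_P$ satisfy $(w\pi)\tau = 1$. If $\R'$ is finite, then $(1,\xi_1)$ and $(w,\eta_1)$ are not adjacent for some such $w$, and the corresponding relator is nontrivial in $\langle Q \mid \R' \rangle$. So no finite subset of $\R$ defines $G(\M)$. Since $Q$ is finite, $G(\M)$ is not finitely presented.
\qed

\section{The freeness problem}

It remains to choose $\B$ so that the two cases of Corollary \ref{dich} cannot be told apart. Let $K$ be the subgroup of Proposition \ref{miha}.

\begin{Proposition}
\label{affine}
There is a bireversible automaton $\B$ over $C = \F_3^4$ with the following property. Given $h \in F_2 \times F_2$, one can compute a minimal, invertible and reversible automaton $\TT_h$ over $C$, such that some state of $\TT_h$ defines an element of $G(\B)$ if and only if $h \in K$.
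\end{Proposition}

\proof
Let $e_1,\ldots,e_4$ be the standard basis of $C$. For distinct $i,i' \in \{1,2,3,4\}$, let $\E_{ii'}$ be the automaton over $C$ with states $\sigma \in \F_3$ and
$$c^{\sigma} = c + \sigma e_{i'}, \qquad \sigma|_c = \sigma + c_i.$$
It is clearly invertible and reversible. It is bireversible since $c$ and $c^{\sigma}$ have the same $i$-th coordinate.

A transformation defined by a state is determined by its action on infinite words. We identify the infinite word $c^{(0)}c^{(1)}\cdots$ with the row vector $\sum_m c^{(m)}t^m \in \F_3[[t]]^4$. Put $z = t/(1-t)$, and let $E_{ii'}$ be the elementary matrix with the entry $z$ in position $(i,i')$. The state $\sigma$ of $\E_{ii'}$ acts as the affine mapping
$$\alpha \mapsto \alpha E_{ii'} + \frac{\sigma}{1-t}\, e_{i'}.$$

Since $E_{ii'}^3 = 1$, every matrix $Z$ in the group generated by the $E_{ii'}$ is a nonempty product of these matrices. Given such a product, let $\E_Z$ be the corresponding product of automata. It is bireversible by Lemma \ref{closure}(i). All its states are affine mappings with linear part $Z$, and the state $(0,\ldots,0)$ is the linear mapping $Z$.

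The element $z$ is transcendental over $\F_3$. Apply a nonempty alternating product of matrices $E_{12}^{\pm 1}$ and $E_{21}^{\pm 1}$ to $e_1$ or to $e_2$, according as it begins with the former or the latter. Each factor raises by one the largest degree in $z$ of a coordinate, so the product is not the identity. Hence $\langle E_{12},E_{21} \rangle$ is the free product of two groups of order $3$, and contains $F_2$. The same holds for $\langle E_{34},E_{43} \rangle$. These two groups commute and intersect trivially, so we may fix an embedding of $F_2 \times F_2$ in the group generated by the $E_{ii'}$.

Let $Z_1,\ldots,Z_m$ generate $K$, and let $\B$ be the union of $\E_{Z_1},\ldots,\E_{Z_m}$. Then $G(\B)$ consists of affine mappings with linear part in $K$, and contains all the linear mappings in $K$. Let $\TT_h$ be the minimization of $\E_h$, which is invertible and reversible by Lemma \ref{closure}(ii). If a state of $\TT_h$ lies in $G(\B)$, its linear part $h$ lies in $K$. Conversely, if $h \in K$, the state $(0,\ldots,0)$ lies in $G(\B)$.
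\qed

Our main result now follows.

\begin{Theorem}
\label{main}
There is an alphabet $X$ for which no algorithm, given a bireversible automaton $\M = (Q,X)$, distinguishes between the following two cases:
\begin{itemize}
\item[(i)] $G(\M)$ is free with basis $Q$;
\item[(ii)] $G(\M)$ contains $F_2 \times F_2$ and is not finitely presented.
\end{itemize}
In particular, the freeness problem for automaton groups is undecidable.
\end{Theorem}

\proof
Let $\B$ be the automaton of Proposition \ref{affine}. Given $h \in F_2 \times F_2$, we compute $\M(\B,\TT_h)$. It is bireversible by Lemma \ref{birev}, and its alphabet does not depend on $h$. By Corollary \ref{dich}, it satisfies (i) if $h \notin K$ and (ii) if $h \in K$. An algorithm distinguishing the two cases would contradict Proposition \ref{miha}.
\qed

Free groups of finite rank have each of the properties listed below, and no group as in Theorem \ref{main}(ii) has any of them. Hence:

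\begin{Corollary}
For bireversible automata over the alphabet of Theorem \ref{main}, it is undecidable whether the automaton group is virtually free, whether it is hyperbolic, whether it is finitely presented, and whether it has no subgroup isomorphic to $\Z^2$.
\end{Corollary}

The last application concerns products of trees. To a bireversible automaton $\M = (Q,X)$ one associates the group
$$\Gamma(\M) = \langle Q \cup X \mid xq = (q|_x)x^q \;\; (x \in X,\; q \in Q) \rangle.$$
We recall from \cite{GM} (see also \cite{BK}) that it acts freely and transitively on the vertices of the product of the regular trees of degrees $2|Q|$ and $2|X|$, preserving the factors. The free groups $F_Q$ and $F_X$ embed in $\Gamma(\M)$ and intersect trivially, and $F_Q$ is the stabilizer of a vertex of the second tree.

\begin{Corollary}
\label{lattice}
It is undecidable whether the lattice $\Gamma(\M)$ acts faithfully on the second tree, even when the degree of that tree is a suitable fixed number.
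\end{Corollary}

\proof
The kernel of this action is the largest normal subgroup of $\Gamma(\M)$ contained in $F_Q$. By Theorem \ref{main}, it suffices to show that it equals the kernel $N$ of $F_Q \to G(\M)$.

In $\Gamma(\M)$ we have $xg = (g\wt{x})x^g$ for all $x \in X$ and $g \in F_Q$. If $g \in N$, this gives $xgx\inv = g\wt{x}$. Since $\wt{x}$ permutes $N$, the subgroup $N$ is normal in $\Gamma(\M)$. Conversely, let $N' \leq F_Q$ be normal in $\Gamma(\M)$, and let $g \in N'$. Then $(g\wt{x})x^gx\inv \in N'$, and $F_Q \cap F_X = 1$ forces $x^g = x$ and $g\wt{x} \in N'$. Hence $N' \leq N$ by Proposition \ref{dual}(i).
\qed

\section{Example and open problems}

The construction is already of interest for the simplest choices of $\B$ and $\TT$.

\bigskip

\noindent
{\bf Example.} Let $C = \{0,1\}$, and let $\B$ have a single state, acting as the identity. We identify the eight path letters with their labels. By Lemma \ref{path}, they freely generate a free group, and only families I and II are needed to see this.

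For instance, take $q = (0,1,0)$ and $q' = (0,0,0)$. The word $[q,q']$ is a loop at every state in these two families. Reading it in family II with $(j,k) = (1,2)$, we get the path
$$0 \xrightarrow{q \,|\, q} 1 \xrightarrow{q' \,|\, (1,0,0)} 1 \xrightarrow{q\inv \,|\, q\inv} 0 \xrightarrow{(q')\inv \,|\, (q')\inv} 0.$$
The first coordinates of the output have sum $1$, so the output is not a loop in family II with $k = 1$. Thus $[q,q']$ moves a word of length $2$ over $X$.

Now let $\TT$ have a single state $\tau$, so that $\M(\B,\TT)$ has $24$ states. If $\tau$ exchanges $0$ and $1$, the automaton group is free of rank $24$. If $\tau$ is the identity, all addresses are equal and the group is
$$\langle Q \mid [\xi, w\eta w\inv] \;\; (\xi \mbox{ white},\; \eta \mbox{ black},\; w \in F_P) \rangle.$$

\bigskip

The alphabet in Theorem \ref{main} is very large, and our relators involve inverses in an essential way. This suggests two questions.

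\begin{Problem}
Is the freeness problem for automaton groups decidable over an alphabet with two letters?
\end{Problem}

By Theorem \ref{part}, deciding whether the states form a basis reduces to the bireversible case over the same or a smaller alphabet.

\begin{Problem}
Is it decidable whether the semigroup generated by a bireversible automaton is free?
\end{Problem}

For arbitrary automata the answer is negative \cite{DRW}.

\end{document}
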